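\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\on}{\operatorname}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\FT}{\mathcal{F}}
\newcommand{\rs}{\mathrm{rs}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Ohno--Nakagawa reflection via $p$-adic integration]{Ohno--Nakagawa reflection for graded Lie algebras via $p$-adic integration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local reflection theorem of Ohno--Nakagawa type for every stably graded simple Lie algebra, in large residue characteristic. It says that the Fourier transform for Tate duality takes the count of integral orbits to the same count for the Langlands dual grading. The proof uses $p$-adic integration on twisted Hitchin systems. As a consequence we obtain reflection identities over rings of $S$-integers.
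\end{abstract}

\maketitle

\section{Introduction}
\subsection{Reflection theorems for integral orbits}
Let $h(D)$ be the number of $\on{GL}_2(\mathbb{Z})$-classes of integral binary cubic forms of discriminant $D$, each weighted by the inverse order of its stabilizer. Let $h_3(D)$ be the same count for forms whose middle coefficients are divisible by $3$. Ohno \cite{Oh} conjectured and Nakagawa \cite{Na} proved that $h_3(-27D)$ equals $3h(D)$ for $D>0$ and $h(D)$ for $D<0$. Since then it has been a problem to find the general law of which this identity is an instance. Analogues that count number fields were given in \cite{CRT}.

O'Dorney \cite{OD1} reduced the problem to a local one. Suppose that a representation has a finite abelian generic stabilizer $M$. Over a local field $K$, counting integral orbits with fixed invariants gives a function on $H^1(K,M)$. A \emph{local reflection theorem} identifies the Fourier transform of this function with the orbit count for a second representation, and Poisson summation then gives a global identity. He proved local reflection theorems for binary cubic forms in \cite{OD1}, and for pairs of ternary quadratic forms in \cite{OD2}. He also conjectured a reflection theorem for pairs of $n$-ary quadratic forms with $n$ odd, and proved it for odd cubefree discriminant. These proofs rest on explicit descriptions of the orbits.

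\subsection{Reflection theorems for graded Lie algebras}
In this paper we prove a local reflection theorem for all stable Vinberg representations at once. We show that the second representation is given by Langlands duality.

Let $G$ be a simply connected or adjoint simple group, with a stable grading $\g=\bigoplus_{i\in\mathbb{Z}/m}\g_i$ of its Lie algebra. The fixed group $H$ acts on $V=\g_1$, and the invariants take values in an affine space $\fc_1$. For $a\in\fc_1$ of nonzero discriminant, the stabilizer $M_a$ is finite abelian. Many of the spaces of arithmetic invariant theory arise in this way, see \cite{BH,RLYG,Th}. Here are some of them.
\[
\begin{array}{c|c|c|c|c}
\text{type}&m&\on{Lie}H&V&|M_a|\\ \hline
G_2&3&\mathfrak{gl}_2&(\text{binary cubic forms})\oplus 1&3\\
F_4&4&\mathfrak{gl}_2\times\mathfrak{sl}_3&(2\otimes\on{Sym}^23)\oplus 2&2^2\\
{}^2A_{n-1}&2&\mathfrak{so}_n&\text{traceless symmetric matrices}&2^{n-1}\\
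D_4&2&\mathfrak{sl}_2^4&2\otimes2\otimes2\otimes2&2^4\\
{}^3D_4&3&\mathfrak{sl}_3&\text{ternary cubic forms}&3^2\\
E_6&3&\mathfrak{sl}_3^3&3\otimes3\otimes3&3^3\\
E_7&2&\mathfrak{sl}_8&\wedge^48&2^7\\
E_8&2&\mathfrak{so}_{16}&\text{half-spin}&2^8\\
E_8&3&\mathfrak{sl}_9&\wedge^39&3^4\\
E_8&5&\mathfrak{sl}_5^2&5\otimes\wedge^25&5^2
\end{array}
\]
The dual group $\check G$ carries a stable grading $(\check H,\check V)$ with the same space of invariants, and $\check M_a$ is the Cartier dual of $M_a$. A class $\xi\in H^1(K,M_a)$ is a $K$-point of the stack $[V/H]$ over $a$. We write $N_a(\xi)$ for its number of integral models, and define $\check N_a$ in the same way.

\begin{theorem}[cf. Theorem \ref{thm: local}]\label{thm intro: local}
There is a number $p_0$, depending only on the graded group, with the following property. Let $K$ be a non-Archimedean local field of residue characteristic $p>p_0$, and let $a\in\fc_1(\mathcal{O}_K)$ have nonzero discriminant. Then for all $\eta\in H^1(K,\check M_a)$,
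\[
\frac{1}{|M_a(K)|}\sum_{\xi\in H^1(K,M_a)}\langle\xi,\eta\rangle\,N_a(\xi)=\check N_a(\eta).
\]
\end{theorem}

There is no restriction on the valuation of the discriminant. In type $E_8$ the theorem says that $N_a$ is its own Fourier transform. We write $\FT$ for the transform on the left-hand side, over any local field.

\begin{theorem}\label{thm intro: global}
Let $E$ be a number field. Let $S$ be a finite set of places containing the Archimedean places and those of residue characteristic at most $p_0$. Let $a\in\fc_1(\mathcal{O}_{E,S})$ have nonzero discriminant. For any functions $f_v$ on $H^1(E_v,M_a)$, $v\in S$, we have
\[
\sum_{x\in[V/H]_a(\mathcal{O}_{E,S})}\frac{\prod_{v\in S}f_v(x)}{|\on{Aut}x|}
=\sum_{x\in[\check V/\check H]_a(\mathcal{O}_{E,S})}\frac{\prod_{v\in S}\FT f_v(x)}{|\on{Aut}x|}.
\]
\end{theorem}

We do not treat the primes $p\le p_0$, which include those dividing $m$, and we do not compute $p_0$. In particular we do not recover the identities of \cite{Na,OD1,OD2} over $\mathbb{Z}$. The case ${}^2A_{n-1}$ bears on O'Dorney's conjecture only at large primes and for pairs whose first form is unimodular.

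Our method is that of Groechenig, Wyss and Ziegler. They used $p$-adic integration to prove the mirror symmetry conjecture of Hausel and Thaddeus \cite{GWZ1} and to reprove Ng\^o's geometric stabilization theorem \cite{GWZ2}. Theorem \ref{thm intro: local} can be viewed as a graded counterpart of the non-standard fundamental lemma proved in \cite{Ngo}.

Three further ingredients are needed. First, the grading defines an action of $\mu_m$ on the moduli stack of $G$-Higgs bundles on a curve, whose fixed points are families of orbits in $V$. We integrate over $\mu_m$-equivariant arcs, so that the volume counts these fixed points. Second, we twist the stack by gerbes supported at the discriminant. Duality turns the twist into a character, and we obtain a product formula for each global cohomology class separately. Third, we extract the local identity from the product formula by passing to covers of the curve and using positivity. No orbit count has to be evaluated.

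\subsection{Structure of the article}
Section \ref{sec: graded} introduces the dual gradings and their orbit counts. Section \ref{sec: integration} contains a volume formula for equivariant arcs and the duality for generic Hitchin fibers. In Section \ref{sec: twisted} we construct the twisted Hitchin systems and prove the product formula, Theorem \ref{thm: product}. The two main theorems are deduced in Section \ref{sec: proof}.

\section{Graded Lie algebras and orbit counting}\label{sec: graded}
\subsection{Stable gradings}
Let $G$ be a quasi-split absolutely almost simple group over $\mathbb{Q}$, either simply connected or adjoint. Fix a pinning, with maximal torus $T$, Weyl group $W$ and principal nilpotent elements $e,f$. Let $\vartheta:\mu_m\to\on{Aut}(G)$ be a homomorphism preserving the pinning, and put $\theta(\zeta)=\on{Ad}(\rho^\vee(\zeta))\vartheta(\zeta)$. Let $\g_i$ be the subspace where $\theta(\zeta)=\zeta^i$, and put $H=G^\theta$ and $V=\g_1$. The group $H$ may be disconnected.

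Let $\fc=\g/\!\!/G=\ft/W$, with regular semisimple locus $\fc^{\rs}$ and Kostant section $\kappa:\fc\to e+\g^f$. Let $J\to\fc$ be the regular centralizer. Throughout the paper,
\begin{equation}\label{eq: action}
\zeta\in\mu_m\text{ acts on }G\text{ by }\theta(\zeta)^{-1},\text{ and on }\g\text{ by }\zeta\,\theta(\zeta)^{-1}.
\end{equation}
This induces actions on $[\g/G]$, $\fc$ and $J$, and $\kappa$ is equivariant. The fixed locus $\fc_1\subset\fc$ is an affine space, and $\kappa$ restricts to a section of $\pi:V\to\fc_1$.

\begin{definition}
The grading is \emph{stable} if $\fc_1^{\rs}=\fc_1\cap\fc^{\rs}$ is non-empty and $M_a=J_a^{\mu_m}$ is finite for $a\in\fc_1^{\rs}$.
\end{definition}

By \cite{RLYG}, over $\overline{\mathbb{Q}}$ every grading for which $\g_1$ has a closed orbit with finite stabilizer is conjugate to one of these. From now on the grading is stable.

For a geometric point $a$ of $\fc_1^{\rs}$, the group $\mu_m$ fixes no nonzero cocharacter of the torus $J_a$. Hence the norm map of $J_a$ is trivial, and $1-w$ is an isogeny for any generator $w$ of $\mu_m$. It follows that
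\begin{equation}\label{eq: H1 vanishes}
H^1(\mu_m,J_a)=0,\qquad M_a\subset J_a[m].
\end{equation}
In particular $\pi^{-1}(a)=(G/J_a)^{\mu_m}=H/M_a$. So the Kostant section identifies the fiber $[V/H]_a$ with $BM_a$.

\subsection{The dual grading}
Let $\check G$ be the pinned quasi-split group with the dual root datum. The homomorphism $\vartheta$ gives one for $\check G$, and we mark all the resulting objects with a check. Fix a positive definite form $\beta:X_*(T)\to X^*(T)$ invariant under $W$ and under diagram automorphisms. We use it to identify $\ft$ with $\check\ft$, and $\fc$ with $\check\fc$. These identifications respect the actions of $\mu_m$.

We recall the description of $J$ from \cite{DG} and \cite[\S\S2.3--2.4]{Ngo}. Let $J^1=(\on{Res}_{\ft/\fc}T)^W$ and let $J^0$ be its fiberwise identity component. A section $t$ of $J^1$ satisfies $\alpha(t)=\pm1$ on the hyperplane of each root $\alpha$. The group $J$ is the open subgroup of $J^1$ where all these signs are $+1$. We have $J=J^1$ if $G$ is simply connected, and $J=J^0$ if $G$ is adjoint.

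Consequently $J$ and $\check J$ are dual tori over $\fc^{\rs}$, compatibly with $\mu_m$, and the dual grading is stable. Moreover $2\beta$ induces an equivariant \'etale homomorphism
\[
\phi:J\longrightarrow\check J .
\]

For $a\in\fc_1^{\rs}$ put $\check\Lambda=X_*(\check J_a)=X^*(J_a)$. The connecting map and the projection to coinvariants give isomorphisms
\begin{equation}\label{eq: cartier}
\check M_a(-1)=(\check\Lambda\otimes\mathbb{Q}/\mathbb{Z})^{\mu_m}\cong H^1(\mu_m,\check\Lambda)\cong\on{Hom}(\mu_m,\check\Lambda_{\mu_m})=X^*(M_a)(-1).
\end{equation}
So $\check M_a$ is the Cartier dual of $M_a$. Exchanging $G$ and $\check G$ changes this pairing only by a sign.

We spread out all these objects over a localization of $\mathbb{Z}$. We take $p_0$ larger than $2m|W|$, the discriminant of $\beta$ and the inverted primes. It will be enlarged in Lemma \ref{lem: transversal} and in Subsection \ref{subsec: transfer}.

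\subsection{Integral models}
Let $K$ be a local field with ring of integers $\mathcal{O}$ and residue characteristic $p>p_0$. We call $a\in\fc_1(\mathcal{O})$ \emph{regular} if $a\in\fc^{\rs}(K)$, and \emph{good} if $a\in\fc^{\rs}(\mathcal{O})$.

\begin{definition}
Let $a$ be regular and let $\xi$ be an $M_a$-torsor over $K$. A \emph{model} of $\xi$ is an $\mathcal{O}$-point of $[V/H]$ over $a$, together with an isomorphism of its generic fiber with $\xi$. We let $N_a(\xi)$ be the number of models up to isomorphism.
\end{definition}

To make this concrete, embed $H$ in $\on{GL}_d$ and put $Y=\on{GL}_d\times^HV$, an affine scheme. By Hilbert's Theorem 90, $\xi$ is represented by a point $y\in Y(K)$, and
\begin{equation}\label{eq: orbital}
N_a(\xi)=\#\{h\in\on{GL}_d(K)/\on{GL}_d(\mathcal{O}):\ h^{-1}y\in Y(\mathcal{O})\}.
\end{equation}
This number is finite, because $(h,a)\mapsto h\kappa(a)$ is a finite morphism over $\fc_1^{\rs}$. The Kostant section shows that $N_a(0)\geq1$.

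Let $\langle\xi,\eta\rangle=\exp(2\pi i\on{inv}(\xi\cup\eta))$ be the Tate pairing, and put
\[
\FT f(\eta)=|M_a(K)|^{-1}\sum_\xi\langle\xi,\eta\rangle f(\xi).
\]
Since $|H^1(K,M_a)|=|M_a(K)|\,|\check M_a(K)|$, Fourier inversion gives
\begin{equation}\label{eq: inversion}
f(0)=|\check M_a(K)|^{-1}\sum_\eta\FT f(\eta).
\end{equation}
Our main theorem, proved in Section \ref{sec: proof}, is the following.

\begin{theorem}\label{thm: local}
For every regular $a$ we have $\FT N_a=\check N_a$.
\end{theorem}

If $a$ is good, then $[V/H]_a=BM_a$ over $\mathcal{O}$. Both sides are then the characteristic function of the unramified classes.

\begin{lemma}\label{lem: constancy}
Let $a$ be regular. There is an $\varepsilon>0$ with the following property. For every finite extension $K_1/K$ and every $a'\in\fc_1(K_1)$ within distance $\varepsilon$ of $a$, there are dual isomorphisms $M_{a'}\cong M_a$ and $\check M_{a'}\cong\check M_a$ over $K_1$, under which $N_{a'}=N_a$ and $\check N_{a'}=\check N_a$.
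\end{lemma}
\begin{proof}
On a small rigid polydisc around $a$, the finite \'etale groups $M$ and $\check M$ are constant. By rigidity of representations of $M_a$, we may assume $M_{a'}=g(a')M_ag(a')^{-1}$, where $g$ is analytic with values in $\on{GL}_d$ and $g(a)=1$. Then $h\kappa(a)\mapsto hg(a')^{-1}\kappa(a')$ is an equivariant isomorphism $Y_a\to Y_{a'}$.

The elements $h\in\on{GL}_d(\overline K)$ for which one of these two points is integral form a bounded set, by the finiteness noted after \eqref{eq: orbital}. Embed $Y$ equivariantly in a linear representation. For $a'$ close to $a$ the two points then differ by an integral vector, so the isomorphism matches the integral points. The same argument applies to $\check G$.
\end{proof}

Let $\Delta=\fc_1\setminus\fc_1^{\rs}$, a divisor, with its reduced structure.

\begin{lemma}\label{lem: transversal}
After enlarging $p_0$, there are a smooth fiberwise dense open subset $\Delta^\circ\subset\Delta$ and a constant $B_0$ with the following property. If $k$ is a finite field of characteristic $p>p_0$ and $a\in\fc_1(k[[t]])$ meets $\Delta^\circ$ transversally, then $N_a\le B_0$ and $\check N_a\le B_0$.
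\end{lemma}
\begin{proof}
We first work in characteristic zero. We have $\dim V=\dim H+\dim\fc_1$, and each fiber of $\pi$ is a finite union of orbits \cite{Vi}. So every component of a fiber contains a dense orbit of dimension $\dim H$.

On the smooth locus $V^{\mathrm{sm}}$ of $\pi$, the action gives a map $\on{Lie}H\to\ker d\pi$ between vector bundles of the same rank. Its degeneracy locus lies over $\Delta$ and is nowhere dense in each fiber. Hence it has codimension at least two. Being the zero locus of a determinant, it is empty. Thus $[V^{\mathrm{sm}}/H]\to\fc_1$ is \'etale.

By stratifying $\pi^{-1}(\Delta)$ and using generic smoothness, we find $\Delta^\circ$ such that the image of $d\pi$ contains the tangent space of $\Delta$ at every point over $\Delta^\circ$. Both statements spread out, for $G$ and for $\check G$.

Now lift a model over $a$ to $V(\bar k[[t]])$. Its derivative at $t=0$ maps to a vector transversal to $\Delta$. So $d\pi$ is surjective there, and the model lies in $[V^{\mathrm{sm}}/H]$. This stack is \'etale and of finite type over $\fc_1$, so it has a bounded number of $k[[t]]$-points over $a$.
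\end{proof}

We shall also use Poisson summation in the form introduced in \cite{OD1}. It follows from Poitou--Tate duality and the global Euler characteristic formula \cite[I.4.10 and I.5.1]{Mi}.

\begin{prop}\label{prop: poisson}
Let $E$ be a global field and let $M,\check M$ be Cartier dual finite Galois modules of order invertible in $E$. For each place $v$ let $f_v$ be a function on $H^1(E_v,M)$, equal for almost all $v$ to the characteristic function of the unramified classes. Then
\[
\frac1{|M(E)|}\sum_{\xi\in H^1(E,M)}\prod_vf_v(\xi)=\frac1{|\check M(E)|}\sum_{\eta\in H^1(E,\check M)}\prod_v\FT f_v(\eta).
\]
\end{prop}

\section{Equivariant $p$-adic integration and Hitchin fibers}\label{sec: integration}
In this section and the next, $k$ is a finite field with $q$ elements and characteristic $p>p_0$.

\subsection{Volumes of equivariant arcs}
Put $s=u^m$ and $F=k((s))$, with $|s|=q^{-1}$. The stack $\mathbb{D}=[\on{Spec}k[[u]]/\mu_m]$ has generic point $\on{Spec}F$ and closed point $B\mu_m$.

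Let $\cX$ be a smooth algebraic stack over $k$ with an action of $\mu_m$. An \emph{arc} is an equivariant morphism $\on{Spec}k[[u]]\to\cX$. Its special point is a $k$-point of the homotopy fixed stack $\cX^{\mu_m}$. Its generic point is an $F$-point of the form $\cX^\flat=\cX_{k((u))}/\mu_m$.

Let $\omega$ be a nowhere vanishing section of the determinant of the cotangent complex. Suppose that a dense invariant open substack $\cX^\circ$ is a gerbe over an algebraic space, with finite \'etale band. The isomorphism classes in $\cX^{\circ\flat}(F)$ then form an $F$-analytic manifold. We give it the measure $|\omega|/|\on{Aut}|$.

For a virtual representation $R$ of $\mu_m$, with weight spaces $R_j$, put
\[
c(R)=\sum_{j=1}^m\frac jm\dim R_j.
\]
The next lemma is a form of the orbifold formula of \cite{DL} and \cite{GWZ2}.

\begin{lemma}\label{lem: volume}
Assume that passing to the generic point is fully faithful on arcs. Let $z\in\cX^{\mu_m}(k)$ have finite automorphism group, and let $T_z\cX$ be the tangent complex. Then the points of $\cX^{\circ\flat}(F)$ that come from arcs with special point isomorphic to $z$ have total volume $q^{-c(T_z\cX)}/|\on{Aut}z|$.
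\end{lemma}
\begin{proof}
If $\cX$ is an algebraic space, choose homogeneous formal coordinates at $z$. Along arcs through $z$, the coordinate in a direction of weight $j\in\{1,\dots,m\}$ ranges over $u^jk[[s]]$. This set has volume $q^{-j/m}$, which gives the formula.

In general choose a smooth chart through $z$, and let $Z$ be the fiber product over $\cX$ of its $\mu_m$-translates. Then $Z$ is an algebraic space, $Z\to\cX$ is smooth and equivariant, and $z$ lifts to a fixed point $z_0$. Let $x$ be an arc with special point isomorphic to $z$. For each of the $|\on{Aut}z|$ isomorphisms, the lifts of $x$ through $z_0$ form a polydisc of volume $q^{-c(T_{z_0}(Z/\cX))}$, by the same computation. The preimage of $\cX\setminus\cX^\circ$ has measure zero. The lemma now follows from Fubini's theorem for $Z^\flat\to\cX^\flat$.
\end{proof}

\subsection{The Hitchin systems}\label{subsec: hitchin}
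Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $k$. Let $L$ be a line bundle of degree greater than $2g$, with a chosen square root. The Hitchin stack $\cM$ classifies sections over $C$ of $[\g_L/G]$, and the Hitchin base $\cA$ classifies sections of $\fc_L$. Let $\cP\to\cA$ be the Picard stack of $J$-torsors on $C$.

Let $\cA^\heartsuit$ be the locus of generically regular semisimple sections, and $\cA^\diamondsuit$ the locus of sections transversal to the discriminant. We use the following facts from \cite[\S\S4.2, 4.3, 4.6, 4.7, 4.14, 4.16]{Ngo}.
\begin{enumerate}
\item Over $\cA^\heartsuit$, the stack $\cM$ is smooth and the map to $\cA$ is flat.
\item Over $\cA^\heartsuit$, the regular locus of $\cM$ is dense in every fiber. It is a $\cP$-torsor, trivialized by the Kostant section.
\item The open set $\cA^\diamondsuit$ is non-empty. Over it, every point of $\cM$ is regular and the cameral covers are smooth and geometrically connected. There $\cP$ is an abelian scheme up to finite \'etale groups of components and of automorphisms.
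\end{enumerate}
The action \eqref{eq: action} induces actions of $\mu_m$ on all these objects, and the Kostant section is equivariant. The same holds for $\check\cM$ and $\check\cP$, over the same base $\cA$.

\subsection{Duality for generic fibers}
Let $b\in\cA^{\diamondsuit\flat}(F)$. In this subsection $J$ and $\check J$ denote the resulting group schemes on $C_F$, and $H^i$ is \'etale cohomology of $C_F$. Let $j:U_b\to C_F$ be the complement of the discriminant. There $J$ and $\check J$ are dual tori $T_b$ and $\check T_b$.

A class $\tau\in H^2(j_!T_b[m])$ defines a character of $H^1(\check J)$ by
\begin{equation}\label{eq: character}
\chi_\tau(P)=\exp\bigl(2\pi i\on{inv}\on{tr}(\tau\cup\delta P)\bigr).
\end{equation}
Here $\delta P\in H^2(U_b,\check T_b[m])$ is the Kummer class of $P|_{U_b}$, and $\on{tr}:H^4(\mu_m^{\otimes2})\to H^2(F,\mu_m)$ is the trace.

The following is the form of Langlands duality for Hitchin fibers \cite{HT,DP} that we need. The argument for (a) follows \cite{GWZ1}.

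\begin{prop}\label{prop: duality}
(a) The groupoids $\cP_b(F)$ and $\check\cP_b(F)$ have the same volume, for invariant top forms that correspond under $\phi$.

(b) The image of $\tau$ in $H^2(J)$ vanishes if and only if $\chi_\tau$ is trivial.
\end{prop}
\begin{proof}
Fix a prime $\ell\neq p$ and put
\[
A^i=\varinjlim_nH^i(j_*T_b[\ell^n]),\qquad B^i=\varprojlim_nH^i(j_*T_b[\ell^n]).
\]
Define $\check A^i$ and $\check B^i$ in the same way. Poincar\'e duality for $j_*$ \cite[Dualit\'e, \S\S1--2]{De} and local Tate duality show that $A^i$ is dual to $\check B^{4-i}$, and $\check A^i$ to $B^{4-i}$.

These groups are finite. Indeed, the geometric monodromy of $T_b$ is $W$. So the geometric cohomology of $j_*V_\ell T_b$ sits in degree one, where it is the rational Tate module of an abelian variety over $F$. Such a module has no Galois cohomology, since $\ell\ne p$.

We have $J^1[\ell^n]=j_*T_b[\ell^n]$, the sheaf $J^0$ is $\ell$-divisible, and $J^1/J^0$ is a finite skyscraper sheaf. Kummer theory therefore gives exact sequences
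\begin{gather*}
0\to H^{i-1}(J^1)\otimes\mathbb{Q}_\ell/\mathbb{Z}_\ell\to A^i\to H^i(J^1)\{\ell\}\to0,\\
0\to\varprojlim_nH^{i-1}(J^0)/\ell^n\to B^i\to T_\ell H^i(J^0)\to0,
\end{gather*}
where $\{\ell\}$ denotes $\ell$-power torsion. By finiteness, the divisible term and the torsion-free term vanish. So $H^i(J^1)$, and hence $H^i(J^0)$, is the sum of a finite $\ell$-group and a uniquely $\ell$-divisible group. Moreover $H^i(J^1)\{\ell\}=A^i$ and $H^i(J^0)\{\ell\}=B^{i+1}$. The pair $(J,\check J)$ is either $(J^1,\check J^0)$ or $(J^0,\check J^1)$. In both cases we obtain perfect pairings
\begin{equation}\label{eq: perfect}
H^i(J)\{\ell\}\times H^{3-i}(\check J)\{\ell\}\longrightarrow\mathbb{Q}_\ell/\mathbb{Z}_\ell .
\end{equation}

Take $i=2$. Up to sign, the image of $\tau$ pairs with $P$ to give the $\ell$-part of $\on{inv}\on{tr}(\tau\cup\delta P)$. In the first case this is the definition. In the second it holds because the two Bockstein maps on $U_b$ are adjoint. This proves (b).

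For (a), put $h^i(J)=|H^i(J)\{\ell\}|$ and $e(J)=\prod_ih^i(J)^{(-1)^i}$. The kernel and cokernel of $\phi$ are constructible sheaves of order prime to $p$. Tate's local Euler characteristic formula then gives $e(J)=e(\check J)$. On the other hand \eqref{eq: perfect} gives $e(J)=e(\check J)^{-1}$. Hence $e(J)=1$, and by \eqref{eq: perfect} again this means
\[
h^1(J)/h^0(J)=h^1(\check J)/h^0(\check J).
\]
The compact group $H^1(J)$ is the product of a pro-$p$ group and a finite group of order prime to $p$. The automorphism group $H^0(J)$ has order prime to $p$. The same holds for $\check J$. Since $\phi$ is a measure-preserving isomorphism on the pro-$p$ factors, (a) follows.
\end{proof}

\section{Twisted Hitchin systems and the product formula}\label{sec: twisted}
We keep $C$ and $L$ as in Subsection \ref{subsec: hitchin}, and fix a generically regular section $a$ of $(\fc_1)_L$. It is a fixed point of $\cA^\heartsuit(k)$. At each closed point $x$, with local field $K_x$, we trivialize the square root of $L$. This gives a regular element $a_x$, with orbit counts $N_x$ and $\check N_x$.

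Let $U\subset C$ be the set of points where $a$ is good, and let $S$ be its complement. We write $M,\check M$ for the finite \'etale groups $M_a,\check M_a$ on $U$. This section is devoted to the following result.

\begin{theorem}\label{thm: product}
For every $\eta\in H^1(k(C),\check M)$ we have
\[
\prod_x\FT N_x(\eta)=\prod_x\check N_x(\eta).
\]
\end{theorem}

\subsection{The twisted moduli stack}
Choose classes $\xi_x\in H^1(K_x,M)$ for $x\in S$, and let $\tau\in H^2_c(U,M)$ be their image under the boundary map. Let $\cS$ be the henselization of $\cA$ at $a$. All the constructions below descend to an equivariant \'etale neighborhood of $a$.

Let $j:\mathcal{U}\to C\times[\cS/\mu_m]$ be the complement of the discriminant, and let $\mathcal{T}$ be the torus $J|_{\mathcal{U}}$. Proper base change gives
\[
H^2(C\times[\cS/\mu_m],j_!\mathcal{T}[m])=H^2(C\times B\mu_m,j_!\mathcal{T}[m]).
\]
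The closed fiber of $\mathcal{U}$ is $U\times B\mu_m$, where we have the inclusion $M\subset\mathcal{T}[m]$. So $\tau$ defines a class in this group, which we also call $\tau$. Pushing it forward along $j_!\mathcal{T}[m]\to J$ gives a $J$-gerbe $\mathcal{G}$ on $C\times[\cS/\mu_m]$.

Let $\cH$ be the pull-back of $[\g_L/G]\to\fc_L$ to $C\times[\cS/\mu_m]$. It has an action of $BJ$, and we put $\cH^\tau=\cH\times^{BJ}\mathcal{G}$. Let $\cM^\tau\to\cS$ be the stack of sections of $\cH^\tau$ along $C$. It carries an action of $\mu_m$.

\begin{lemma}\label{lem: form}
Forgetting the action, $\cM^\tau$ becomes isomorphic to $\cM\times_{\cA}\cS$ over a finite extension of $k$.
\end{lemma}
\begin{proof}
Over the strict henselization $\cS^{\mathrm{sh}}$, the class $\tau$ lies in $H^2_c(U_{\bar k},\mathcal{T}[m])$. This group is generated by the cycle classes $\lambda\cdot[y]$, where $y\in U(\bar k)$ and $\lambda$ is a cocharacter of $\mathcal{T}_y$. Such a class is the Kummer boundary of a class in $H^1$ of $\mathcal{T}$ with support in $y\times\cS^{\mathrm{sh}}$. So it maps to zero in $H^2(C\times\cS^{\mathrm{sh}},J)$, and $\mathcal{G}$ is trivial there.
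\end{proof}

In particular $\cM^\tau$ is smooth. Its regular locus is a $\cP$-torsor, whose complement has codimension at least two by facts (1)--(3) of Subsection \ref{subsec: hitchin}. Choose a generator of the line bundle $\det\Omega_{\cS}\otimes\det R\Gamma(C,\on{Lie}J)$ on the local scheme $\cS$. It gives a nowhere vanishing top form on the regular locus, which extends to a nowhere vanishing form $\omega$ on $\cM^\tau$. Through $d\phi$, the same generator gives a form $\check\omega$ on $\check\cM_{\cS}$.

Let $B$ be the polydisc of arcs of $\cS$. Each $b\in B$ is a morphism $\mathbb{D}\to[\cS/\mu_m]$, along which we pull back $\cH^\tau$.

\begin{lemma}\label{lem: extension}
For $b\in B$, restriction is an equivalence from the sections of $\cH^\tau$ over $C\times\mathbb{D}$ to its sections over $C_F$.
\end{lemma}
\begin{proof}
Let $R$ be the strict henselization of $C\times\on{Spec}k[[s]]$ at the generic point of the special fiber. Let $Q$ be its fraction field, and put $R'=R[u]$. The class $\tau$ vanishes on $[\on{Spec}R'/\mu_m]$, since on the closed point it is pulled back from a separably closed field. So $\cH^\tau\cong B\mathcal{T}$ there.

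The kernel of reduction on $\mathcal{T}(R')$ is uniquely $m$-divisible. Hence \eqref{eq: H1 vanishes} gives $H^1(\mu_m,\mathcal{T}(R'))=0$. The group $H^1(Q,\mathcal{T})$ is killed by $m$, so it embeds in $H^2(Q,\mathcal{T}[m])=0$. Finally $\mathcal{T}(Q)=\mathcal{T}(R')^{\mu_m}$, because there is no nonzero invariant cocharacter. Thus restriction to $Q$ is an equivalence on $\mathcal{T}$-torsors. By \'etale descent, a section over $C_F$ extends uniquely over the generic point of the special fiber.

It remains to extend over finitely many closed points of the regular surface $C\times\on{Spec}k[[u]]$. \'Etale locally the gerbe is trivial, and a section is a $G$-torsor with a Higgs field. The torsor extends uniquely by \cite[Th\'eor\`eme 6.13]{CS}, and the Higgs field extends by normality. The extension is equivariant because it is unique.
\end{proof}

\subsection{Fixed points and their weights}
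\begin{lemma}\label{lem: fixed}
A $k$-point of $(\cM^\tau)^{\mu_m}$ over $a$ is the same as an $M$-torsor $\xi$ on $U$, together with a model of $\xi+\xi_x$ for every $x\in S$.
\end{lemma}
\begin{proof}
Such a point is a section of $\cH^\tau$ over $C\times B\mu_m$. \'Etale locally on $C$, a section of $\cH$ is a $G$-torsor with a $\mu_m$-action compatible with \eqref{eq: action}, and an invariant Higgs field.

Since $\mu_m$ is linearly reductive, the class of the action in $H^1(\mu_m,G)$ is locally constant on the curve. Over $U$ it comes from $H^1(\mu_m,J_a)=0$, so it is trivial everywhere. Taking fixed points therefore gives an $H$-torsor with a section of $V_L$.

Thus the points in question are the sections of $[V_L/H]_a$, twisted by the $j_!M$-gerbe $\tau$ on $C$. This gerbe is trivialized over $U$ and over the disc at each $x\in S$, and the two trivializations differ by $\xi_x$ over $K_x$. Gluing gives the statement, for the appropriate sign convention in the boundary map.
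\end{proof}

\begin{lemma}\label{lem: weight}
There is a number $c_0$ such that $c(T_z)=c_0$ for every fixed point $z$ over $a$, in either $\cM^\tau$ or $\check\cM$.
\end{lemma}
\begin{proof}
Let $\mathcal{K}$ be the pull-back along $z$ of the relative tangent complex of $\cH^\tau$. It is a perfect complex on $C$, with weight components $\mathcal{K}_j$. As virtual representations, $T_z=T_a\cA+R\Gamma(C,\mathcal{K})$. Over $U$ we have $\mathcal{K}=\on{Lie}J[1]$, so the ranks of the $\mathcal{K}_j$ do not depend on $z$. By Riemann--Roch it remains to consider $\sum_{j=1}^mj\deg\mathcal{K}_j$.

Suppose first that $\tau=0$, and let $\mathcal{E}$ be the $H$-torsor underlying $z$. Then
\[
\mathcal{K}=[\g_{\mathcal{E}}\to\g_{\mathcal{E}}\otimes L\to a^*T_{\fc_L/C}].
\]
By \eqref{eq: action}, the summands $\g_{i,\mathcal{E}}$ of the first term and $\g_{i+1,\mathcal{E}}\otimes L$ of the second have weight $m-i$. Put $d_i=\deg\g_{i,\mathcal{E}}$. The part of the sum that depends on $\mathcal{E}$ is
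\[
\sum_{i=0}^{m-1}(m-i)(d_{i+1}-d_i)=\sum_{i=1}^md_i-md_0.
\]
This vanishes, because $\g$ and $\g_0$ are self-dual representations of $H$. So the sum has the same value as at the Kostant point.

For general $\tau$, choose a finite cover of $C_{\bar k}$ that makes $M$ constant, followed by a cover of degree $m$. The class $\tau$ vanishes on the resulting curve, and the computation above applies there. Degrees multiply by the degree of the cover, so the conclusion is the same.

At the Kostant point we have $\mathcal{K}=\on{Lie}J[1]$ on all of $C$. Since $\on{Lie}J\cong\on{Lie}\check J$ equivariantly, the constants for $G$ and $\check G$ agree.
\end{proof}

\subsection{The dual character}
For $b\in B$ with generic point in $\cA^\diamondsuit$, the restriction of $\tau$ to $C_F$ defines a character $\chi_\tau$ by \eqref{eq: character}. Through the Kostant section, we regard it as a function on the $F$-points of $\check\cM^\flat$ over $b$. By Lemmas \ref{lem: extension} and \ref{lem: fixed} for $\check G$, each such point specializes to a fixed point, which has an underlying class $\eta\in H^1(U,\check M)$.

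\begin{lemma}\label{lem: character}
The value of $\chi_\tau$ at this point is $\prod_{x\in S}\langle\xi_x,\eta\rangle^{\epsilon}$, where $\epsilon=\pm1$ depends only on sign conventions.
\end{lemma}
\begin{proof}
The point is a section of $\check\cH$ over $C\times\mathbb{D}$. On the complement of the discriminant, it differs from the Kostant section by a $\check{\mathcal{T}}$-torsor $P$. So $\on{tr}(\tau\cup\delta P)$ is defined in $H^2(\mathbb{D},\mu_m)=H^2(B\mu_m,\mu_m)$, and we may compute it on the closed fiber.

On $U\times B\mu_m$, the torsor $P$ is induced from $\eta$. As $\tau$ has coefficients in the invariants $M$, only the image of $\delta P$ with coefficients in the coinvariants
\[
\check{\mathcal{T}}[m]_{\mu_m}=\check\Lambda_{\mu_m}(1)
\]
matters. This image is the boundary of $\eta$ for the extension of $\check M$ by $\check\Lambda_{\mu_m}(1)$ obtained from the Kummer sequence.

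An element $w\in\mu_m$ acts on this extension unipotently. It moves an $m$-th root of $y\in\check M$ by the value of the cocycle $(w-1)y$ in \eqref{eq: cartier}. Hence the class of the extension is the sum of a class pulled back from $U$ and, up to sign, of cup product with the tautological class $[u]\in H^1(B\mu_m,\mu_m)$.

The first summand contributes an element of $H^2(k,\mu_m)=0$. The second contributes $\pm\on{tr}(\tau\cup\eta)\cup[u]$, with $\on{tr}(\tau\cup\eta)\in H^1(k,\mathbb{Z}/m)$. Over $F$, the class $[u]$ is the Kummer class of the uniformizer $s$. So up to sign the invariant is the Artin--Verdier pairing of $\tau\in H^2_c(U,M)$ with $\eta$. Since $\tau$ is the boundary of $(\xi_x)$, this is $\pm\sum_{x\in S}\on{inv}(\xi_x\cup\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: product}]
Almost every $b\in B$ has its generic point in $\cA^\diamondsuit$. For such $b$, the $F$-points of $\cM^{\tau\flat}$ over $b$ have the volume of $\cP_b(F)$ if $\mathcal{G}$ is trivial on $C_F$, and there are none otherwise. The integral of $\chi_\tau$ over the fiber of $\check\cM^\flat$ is the volume of $\check\cP_b(F)$ if $\chi_\tau$ is trivial, and zero otherwise. By Proposition \ref{prop: duality} these two numbers agree. Integrating over $B$ gives
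\[
\int_{\cM^{\tau\flat}(F)|_B}|\omega|=\int_{\check\cM^\flat(F)|_B}\chi_\tau\,|\check\omega|.
\]
By Lemma \ref{lem: extension}, both sides are computed by Lemma \ref{lem: volume}. We apply Lemmas \ref{lem: fixed}--\ref{lem: character} and cancel $q^{-c_0}$. The result is
\[
\frac1{|M(U)|}\sum_{\xi\in H^1(U,M)}\prod_{x\in S}N_x(\xi+\xi_x)
=\frac1{|\check M(U)|}\sum_{\eta\in H^1(U,\check M)}\prod_{x\in S}\langle\xi_x,\eta\rangle^\epsilon\check N_x(\eta).
\]
By Proposition \ref{prop: poisson}, the left-hand side equals
\[
\frac1{|\check M(U)|}\sum_{\eta\in H^1(U,\check M)}\prod_{x\in S}\langle\xi_x,\eta\rangle^{-1}\FT N_x(\eta).
\]
The classes $\xi_x$ are arbitrary, and each summand depends only on the restrictions of $\eta$ to $S$. By independence of characters,
\[
\prod_{x\in S}\FT N_x(-\epsilon\eta)=\prod_{x\in S}\check N_x(\eta)\qquad\text{for all }\eta\in H^1(U,\check M).
\]
The right-hand side is real and $\FT N_x(-\eta)=\overline{\FT N_x(\eta)}$, so the sign can be dropped. The factors at $x\in U$ are $1$ on both sides. If instead $\eta$ is ramified at a point of $U$, both products in the theorem vanish.
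\end{proof}

\section{Proof of the reflection theorems}\label{sec: proof}
\subsection{Local fields of positive characteristic}
Let $K=k((t))$ and let $a\in\fc_1(k[[t]])$ be regular. We begin with the trivial class. Define the positive number
\[
r(a)=\FT N_a(0)/\check N_a(0).
\]
Theorem \ref{thm: product} with $\eta=0$ says that $\prod_xr(a_x)=1$.

We will globalize as follows. An element $a\in\fc_1^{\rs}(k(C))$ is a section of $(\fc_1)_L$ for $L=\mathcal{O}(2D)$, where $D$ is any effective divisor that is large enough at the poles of $a$. The local datum $a_x$ is $a$ itself when $x$ is not in the support of $D$.

We also use a standard consequence of weak approximation and Krasner's lemma. Given \'etale algebras of the same degree $n$ at finitely many places of a global field, there is a separable field extension of degree $n$ with these completions.

\begin{lemma}\label{lem: multiplicative}
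If $K'/K$ is a separable extension of degree $n$, then $r(a_{K'})=r(a)^n$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem: constancy} we may assume that $a$ has polynomial coordinates. Take $C=\mathbb{P}^1$, and take $D$ away from the point $x$ given by $t=0$. Let $\Sigma$ be the set of points other than $x$ that lie in $D$ or at which $a$ is not good.

Choose a cover $C'\to C$ of degree $n$ which has completion $K'$ over $x$ and splits completely over $\Sigma$. By Chebotarev's theorem, infinitely many further points split completely. Add such points to $D$ and to $\Sigma$ until the degree condition of Subsection \ref{subsec: hitchin} holds on both curves.

Put $R=\prod_{y\in\Sigma}r(a_y)$. The product formulas on $C$ and $C'$ read $r(a)R=1$ and $r(a_{K'})R^n=1$.
\end{proof}

\begin{lemma}\label{lem: r}
We have $r(a)=1$.
\end{lemma}
\begin{proof}
Suppose first that $a$ meets $\Delta^\circ$ transversally. It continues to do so over the unramified extension of degree $n$. By Lemmas \ref{lem: transversal} and \ref{lem: multiplicative}, the numbers $r(a)^n$ are bounded above and bounded away from zero. So $r(a)=1$.

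In general, take $C=\mathbb{P}^1$ and $L$ of large even degree. Consider the affine space of sections of $(\fc_1)_L$ that agree with $a$ at $t=0$ to the precision required by Lemma \ref{lem: constancy}. It surjects onto the space of $1$-jets at every other point. The $1$-jets that meet $\Delta$ without meeting $\Delta^\circ$ transversally form a subset of codimension at least two.

Hence, over a finite extension $k_1$ of $k$, some section in this space is good or transversal at every other point. The product formula gives $r(a_{k_1((t))})=1$, and Lemma \ref{lem: multiplicative} gives $r(a)=1$.
\end{proof}

\begin{lemma}\label{lem: modulus}
For every $\eta\in H^1(K,\check M_a)$ we have $|\FT N_a(\eta)|=\check N_a(\eta)$.
\end{lemma}
\begin{proof}
Again we may assume that $a$ has polynomial coordinates. The field $K$ has the same Galois group as the henselization of $k(t)$. So $\eta$ is defined over a finite extension $k(C)\subset K$ of $k(t)$. Let $x$ be the corresponding point of $C$, so that $K_x=K$, and choose $D$ away from $x$. Let $\Sigma$ be the set of points other than $x$ that lie in $D$, at which $a$ is not good, or at which $\eta$ is ramified.

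At each point of $\Sigma$, the class $\eta$ is killed by a finite separable extension. Let $n$ be a common multiple of the degrees of these extensions. Choose a cover $C'\to C$ of degree $n$ which splits completely over $x$, and such that $\eta$ vanishes at every point over $\Sigma$. There are infinitely many points of $C$ at which $\eta$ is trivial. Add such points, other than $x$, to $D$ until the degree condition holds on $C'$.

Now apply Theorem \ref{thm: product} on $C'$. At a point not over $x$, either $\eta$ is trivial, or $a$ is good and $\eta$ is unramified. In both cases the two local factors are equal and nonzero, by Lemma \ref{lem: r}. What remains is
\[
\FT N_a(\eta)^n=\check N_a(\eta)^n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: local} in positive characteristic]
We compute $N_a(0)$ in two ways, by \eqref{eq: inversion} and by Lemma \ref{lem: r} with $G$ and $\check G$ exchanged. This gives
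\[
\sum_\eta\FT N_a(\eta)=|\check M_a(K)|\,N_a(0)=\sum_\eta\check N_a(\eta).
\]
By Lemma \ref{lem: modulus}, the right-hand side is $\sum_\eta|\FT N_a(\eta)|$. Hence every $\FT N_a(\eta)$ is real and non-negative, and it equals $\check N_a(\eta)$.
\end{proof}

\subsection{Local fields of characteristic zero}\label{subsec: transfer}
We use the transfer principle of Cluckers and Loeser \cite[Theorem 9.2.4]{CL}. It concerns identities between integrals of constructible motivic functions, depending on parameters in a definable set. In large residue characteristic, the validity of such an identity for all parameters depends only on the residue field of the local field.

\begin{proof}[End of the proof of Theorem \ref{thm: local}]
By \eqref{eq: orbital}, $N_a(\xi)$ is the volume of a definable subset of $\on{GL}_d(K)$, depending on $y\in Y(K)$, divided by the volume of $\on{GL}_d(\mathcal{O})$. So it is a constructible function of $y$. The same holds for $\check N_a$.

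The group $H^1(K,M_a)$ has order at most $|M_a|^2$. We take as parameters $a$, representatives $y_1,\dots,y_r$ of all the $\on{GL}_d(K)$-orbits in $Y_a(K)$, and a point $\check y\in\check Y_a(K)$. The corresponding groups and torsors split over a Galois extension of bounded degree. This extension, its automorphisms and the cocycles are coded by further parameters, as in \cite{CHL}. We also code a generator $\sigma$ of the Galois group of the unramified extension of degree $m$.

The cup product of the classes of $y_i$ and $\check y$ is $n_i$ times the class of the cyclic algebra given by $\sigma$ and a uniformizer, for some $n_i\in\mathbb{Z}/m$. Each value of $r$, of the $n_i$ and of $|M_a(K)|$ is a definable condition on the parameters. The theorem reads
\[
\sum_{i=1}^r\zeta_m^{\,n_i}N_a(y_i)=|M_a(K)|\,\check N_a(\check y),
\]
where $\zeta_m$ is a primitive complex $m$-th root of unity. Changing $\sigma$ replaces this equation by a Galois conjugate, which is equivalent to it. Expanding in a basis of $\mathbb{Z}[\zeta_m]$ turns it into finitely many identities between constructible functions. These hold in positive characteristic. After enlarging $p_0$, they hold in characteristic zero.
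\end{proof}

\subsection{Number fields}
\begin{proof}[Proof of Theorem \ref{thm intro: global}]
An $\mathcal{O}_{E,S}$-point of $[V/H]_a$ is an $M_a$-torsor over $E$ together with a model at every place outside $S$. So the left-hand side of the theorem is
\[
\frac1{|M_a(E)|}\sum_{\xi\in H^1(E,M_a)}\ \prod_{v\in S}f_v(\xi)\prod_{v\notin S}N_{a,v}(\xi).
\]
The right-hand side is the analogous sum for $\check G$ and the functions $\FT f_v$. By Theorem \ref{thm: local} we have $\FT N_{a,v}=\check N_{a,v}$ for $v\notin S$. The two sums are therefore equal by Proposition \ref{prop: poisson}.
\end{proof}

\end{document}
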